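\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{que}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ch}{\operatorname{Ch}}
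\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[THE MEASURE EQUIVALENCE CLASS OF A RAAG]{THE MEASURE EQUIVALENCE CLASS OF A RIGHT-ANGLED ARTIN GROUP: THE FINITE OUT CASE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which countable groups are measure equivalent to a given non-cyclic right-angled Artin group (RAAG) $G$ with finite outer automorphism group. Horbez and Huang, who raised this question, showed that such groups act on the right-angled building of $G$ with amenable stabilizers. This condition turns out not to be sufficient, and we give one which is necessary and sufficient. A countable group is measure equivalent to $G$ if and only if it acts on the building with finite covolume and amenable panel stabilizers, so that any two levels of a wall have commensurable stabilizers. Such an action is unique up to conjugacy. We prove the corresponding statement for graph products of arbitrary countably infinite groups over the same graphs. We also show that every group quasi-isometric to $G$ is uniformly measure equivalent to $G$. The automorphism group of the building has no Haar measure, and we construct a substitute from random atlases.

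\smallskip
\noindent
\textbf{AMS classification numbers}. 20F65, 37A20, 20F36, 20E42
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and Background}
Following Gromov \cite{Gro93}, two countable groups $H$ and $G$ are \emph{measure equivalent} if there is a non-zero standard measure space $\Omega$, called a \emph{coupling}, such that:
\begin{enumerate}
\item $H$ and $G$ have commuting free measure preserving actions on $\Omega$;
\item each of the two actions has a fundamental domain of finite measure.
\end{enumerate}

A basic problem is to find all groups which are measure equivalent to a given group $G$. For $G=\Z$ these are the infinite amenable groups, by the theorem of Ornstein and Weiss \cite{OW80}. For non-amenable $G$ there is a method in two parts, due to Furman. First one finds a group $\mathbf G$ containing $G$ to which every self-coupling of $G$ maps equivariantly. This produces a homomorphism $H\to\mathbf G$ for every $H$ measure equivalent to $G$. Then one decides which subgroups of $\mathbf G$ arise in this way. The model cases are the following.
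\begin{itemize}
\item If $G$ is a lattice in a centerless simple Lie group of higher rank, then $\mathbf G$ is the automorphism group of the Lie group, and the subgroups which arise are its lattices \cite{Fur99}.
\item If $G$ is the mapping class group of a closed orientable surface of genus $\ge3$, then $\mathbf G$ is the extended mapping class group, and the subgroups which arise are those of finite index \cite{Kid10}.
\end{itemize}
In both cases $\mathbf G$ is locally compact, and its Haar measure provides a coupling between $G$ and any other lattice.

Now let $\Ga$ be a finite simplicial graph with vertex set $V$, and let $\{G_v\}_{v\in V}$ be countably infinite groups. Their \emph{graph product} is the quotient of their free product in which $G_v$ and $G_w$ commute whenever $v$ and $w$ are adjacent. When all $G_v$ are $\Z$, this is the right-angled Artin group (RAAG) $G(\Ga)$. We call $\Ga$ \emph{Out-finite} if $|V|\ge 2$, the link of a vertex is never contained in the star of another vertex, and no star separates $\Ga$. By \cite{Ser89,Lau95}, this says that $G(\Ga)$ is not cyclic and $\out(G(\Ga))$ is finite.

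For Out-finite $\Ga$, the first part of the method was carried out by Horbez and Huang \cite{HH22,HH23} for RAAGs, and by Escalier and Horbez \cite{EH24} for graph products. Here $\mathbf G$ is the automorphism group of a right-angled building. It contains infinite symmetric groups and is not locally compact. Accordingly the measure equivalence class of $G(\Ga)$ is large. By \cite[Corollary 5 and Theorem 6]{HH22}, it contains:
\begin{enumerate}
\item all graph products of infinite amenable groups over $\Ga$;
\item all lattices in the automorphism group of the universal cover of the Salvetti complex, some of which are non-uniform.
\end{enumerate}

The first open question in \cite{HH22} asks what can be said about an arbitrary member of this class. A partial answer is \cite[Theorem 5]{HH23}: every member acts on the building with amenable stabilizers, cocompactly if its finite subgroups have bounded order. More is known under extra hypotheses. The RAAGs in the class are determined in \cite{HH24}, and the graph products over Out-finite graphs are classified in \cite[Theorem 1.2]{EH24}. A member with bounded finite subgroups and an integrable coupling is quasi-isometric to $G(\Ga)$ \cite[Theorem 1]{HH23}. In this paper we carry out the second part of the method, with no hypothesis on the other group or on the coupling.

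\subsection{Main results and open questions}
Let $G$ be a graph product as above. For $S\subset V$, let $G_S$ be the subgroup generated by $\{G_v\}_{v\in S}$. A \emph{flat} is a left coset of $G_S$ with $S$ a clique, and a \emph{panel of type $v$} is a left coset of $G_v$. The \emph{building} $\B$ is the set $G$ together with its family of flats. Its elements are called \emph{chambers}, and $\Aut(\B)$ is the group of bijections of $\B$ which permute the flats.

Each coset $gG_{\st(v)}$ is a copy of $G_v\times G_{\lk(v)}$. The panels of type $v$ in this coset form a \emph{wall} $W$, and the cosets of $G_{\lk(v)}$ in it are the \emph{levels} of $W$. We denote the set of levels by $Z_W$. If $H$ acts on $\B$, then the stabilizer $H_W$ permutes $Z_W$. This is the factor action of Huang and Kleiner \cite{HK18}.

An action of a group $H$ on a countable set $Z$ is \emph{cofinite} if the point stabilizers are finite and
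$$\vol(H\bs Z):=\sum_{z\in H\bs Z}\frac1{|H_z|}<\infty.$$

\begin{thm}[=Corollary~\ref{cor:raag}]
\label{intro:raag}
Suppose $\Ga$ is Out-finite. A countable group $H$ is measure equivalent to $G(\Ga)$ if and only if there is an action $H\to\Aut(\B)$ such that:
\begin{enumerate}
\item the action on chambers is cofinite;
\item the stabilizer of each panel is amenable;
\item for each wall $W$, the stabilizers in $H_W$ of any two levels of $W$ are commensurable.
\end{enumerate}
Any two such actions of $H$ are conjugate in $\Aut(\B)$.
\end{thm}

This is a measurable counterpart of the description of groups quasi-isometric to $G(\Ga)$ in \cite{HK18}. Condition (3) cannot be omitted. For every Out-finite $\Ga$, there is a group which acts simply transitively on the chambers, has polycyclic flat stabilizers, and is not measure equivalent to any RAAG (Example~\ref{ex:bad}). So the converse of \cite[Theorem 5]{HH23} is false.

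For general vertex groups we need to keep track of indices. We write $H\sim_t G$ if there is a coupling in which $H$-covolume is $t$ times $G$-covolume on every invariant subset (Definition~\ref{def:index}).

\begin{definition}
\label{def:admissible}
An action $H\to\Aut(\B)$ is \emph{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item The action on chambers is cofinite.
\item For each panel $P$ of type $v$, we have $H_P\sim_t G_v$ with $t=\vol(H_P\bs P)$.
\item For each wall $W$ and each $z\in Z_W$, the stabilizer of $z$ in $H_W$ has finite orbits on $Z_W$.
\end{enumerate}
\end{definition}

\begin{thm}[=Theorem~\ref{thm:main}]
\label{intro:main}
Let $G$ be a graph product of countably infinite groups over an Out-finite graph, and let $H$ be a countable group.
\begin{enumerate}
\item $H$ is measure equivalent to $G$ if and only if $H$ has an admissible action on $\B$.
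\item Any two admissible actions of $H$ are conjugate in $\Aut(\B)$.
\item Given an admissible action, every coupling of $H$ and $G$ has index $\vol(H\bs\B)$, and the two groups are orbit equivalent if and only if $\vol(H\bs\B)=1$.
\end{enumerate}
\end{thm}

\begin{remark}\
\begin{enumerate}
\item The if direction of Theorem~\ref{intro:main} (1) holds for every finite graph (Theorem~\ref{thm:sufficient}).
\item Suppose $G_v$ has an $\ell^2$-Betti number with $0<\beta_n(G_v)<\infty$. By \cite{Gab02}, (A2) then says that $H_P$ is measure equivalent to $G_v$ and $\beta_n(H_P)=\vol(H_P\bs P)\,\beta_n(G_v)$. Taking free or free abelian vertex groups, Theorem~\ref{intro:main} also applies to many RAAGs with transvections.
\end{enumerate}
\end{remark}

Next we compare measure equivalence with quasi-isometry. In general, quasi-isometric RAAGs need not be measure equivalent; the groups $(F_3\times F_3)\ast F_n$ are an example (see the introduction of \cite{HH22}). This does not happen in the finite Out case.

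\begin{thm}[=Theorem~\ref{thm:qi}]
\label{intro:qi}
Suppose $\Ga$ is Out-finite. Then every finitely generated group quasi-isometric to $G(\Ga)$ is uniformly measure equivalent to $G(\Ga)$.
\end{thm}

This is a converse to \cite[Theorem 1]{HH23}. Together the two results show that for a group with bounded finite subgroups, being quasi-isometric, integrably measure equivalent, or uniformly measure equivalent to $G(\Ga)$ is the same thing. One can also trade integrability for a bound on dimension. Recall that $\Ga$ is \emph{star-rigid} if no non-trivial automorphism of $\Ga$ fixes the star of a vertex pointwise.

\begin{cor}[=Corollary~\ref{cor:dim}]
\label{intro:dim}
Suppose $\Ga$ is Out-finite and each of its vertices lies in a clique with $n$ vertices. Let $H$ act geometrically on a $CAT(0)$ cube complex of dimension $\le n$. Then $H$ is measure equivalent to $G(\Ga)$ if and only if it is quasi-isometric to $G(\Ga)$. If $\Ga$ is star-rigid and has no induced $4$-cycle, this happens if and only if $H$ is commensurable with $G(\Ga)$ up to a finite kernel.
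\end{cor}

For instance, the last statement applies with $n=2$ when $\Ga$ is a cycle of length $\ge5$.

We mention two questions which we leave open. Our uniqueness statement only compares admissible actions, and one can ask for more.

\begin{que}
Let $\Ga$ be Out-finite and let $H$ be measure equivalent to $G(\Ga)$. Is every cofinite action of $H$ on $\B$ with amenable flat stabilizers admissible?
\end{que}

Partial conjugations do not respect the building, so a different model is needed for the following.

\begin{que}
Which groups are measure equivalent to $G(\Ga)$ when $\out(G(\Ga))$ contains partial conjugations but no transvections?
\end{que}

\subsection{Comments on the Proof}

\subsubsection{From a coupling to an action}
We start from the action of $H$ and the equivariant map $\theta:\Omega\to\Aut(\B)$ provided by \cite{HH23,EH24}. Conditions (A1) and (A2) come from restricting the coupling to stabilizers. This technique is from \cite[Section 5.2]{Kid11} and \cite[Section 4]{HH23}, and we add the computation of the index. Factor actions are also studied in \cite[Section 8]{HH23}, for integrable couplings. To get (A3) in general, we use $\theta$ to name the levels of a wall at random, starting from a base level. Two levels in one orbit of the stabilizer of the base level receive a given name with the same probability, so the orbit is finite.

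\subsubsection{From an action to a coupling}
This is the main new point. An \emph{atlas} assigns to each wall a simply transitive action of the vertex group on its levels. Atlases on RAAGs, and the fact that an action preserving an atlas is conjugate to an action by left translations, are due to Huang (\cite[Section 5]{Hua17} and \cite[Section 5]{Hua16}). An admissible action usually preserves no atlas. We show that it preserves a probability measure on the space of atlases, and that such a measure gives a coupling.

The measure is built one wall at a time. Condition (A2) gives a random chart which is invariant under a panel stabilizer. By (A3), the closure of the factor action is locally compact, and the image of the panel stabilizer is a lattice in it. So we can average the random chart over a homogeneous space of finite volume. Different walls are then treated independently. The case where $H$ is a graph product over $\Ga$ recovers \cite[Proposition 4.2]{HH22}, which adapts an argument of Gaboriau \cite{Gab05}.

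\subsection{Organization of the Paper}
Section~\ref{sec:prelim} collects facts about graph products and couplings, and states the two rigidity theorems that we use. In Section~\ref{sec:necessary} we show that a coupling gives an admissible action. In Section~\ref{sec:atlas} we prove the converse and deduce Theorem~\ref{intro:main} and Theorem~\ref{intro:raag}. Section~\ref{sec:qi} contains the proofs of Theorem~\ref{intro:qi} and Corollary~\ref{intro:dim}, followed by examples.

\subsection{Index of notation}
\begin{itemize}
\item $H_X$: the stabilizer of $X$ in $H$ (Section~\ref{subsec:notation}).
\item $\B$, $W$, $Z_W$: the building, a wall, and its set of levels (Section~\ref{subsec:gp}).
\item $H\sim_tG$: existence of a coupling of index $t$ (Definition~\ref{def:index}).
\item $\Omega_c$, $\Omega_{F,S}$: pieces of a coupling (Section~\ref{sec:necessary}).
\item $\Ch(W)$, $\A$, $\fa_0$: charts on $W$, atlases, and the reference atlas (Definition~\ref{def:atlas}).
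\item $\cU$, $L$: the group acting on $\A$, and the stabilizer of $\fa_0$ (Section~\ref{subsec:atlas}).
\item $s(\fa)$: the automorphism associated with an atlas $\fa$ (Lemma~\ref{lem:develop}).
\end{itemize}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notations and conventions}
\label{subsec:notation}
We write $\lk(v)$ for the set of vertices adjacent to $v$, and $\st(v)=\lk(v)\cup\{v\}$. The empty set counts as a clique. Vertex groups are always countably infinite. The stabilizer of a point or a subset $X$ in a group $H$ is denoted by $H_X$. Measure spaces are standard and $\sigma$-finite, and we discard invariant null sets without comment.

For a countable set $Z$, we give $\Sym(Z)$ the topology of pointwise convergence. The following standard fact will be used twice.

\begin{lem}
\label{lem:lattice}
Let $L\le\Sym(Z)$ be a closed subgroup whose point stabilizers have finite orbits. Let $D\le L$ act cofinitely on $Z$. Then $L$ is locally compact and unimodular, its point stabilizers are compact and open, and $D$ is a lattice in $L$.
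\end{lem}

\begin{proof}
The group $L_z$ is open. It is compact, since it is a closed subgroup of a product of finite symmetric groups. As $D\cap L_z$ is finite, $D$ is discrete. Take the left Haar measure which gives $L_z$ measure $1$. The group $D$ permutes the left cosets of $L_z$ as it permutes the orbit $Lz$. So the left action of $D$ on $L$ has a fundamental domain of measure $\vol(D\bs Lz)<\infty$. A right translate of this domain is again a fundamental domain, hence has the same measure. Thus $L$ is unimodular and $D$ is a lattice.
\end{proof}

\subsection{Basics about graph products}
\label{subsec:gp}
A product $a_1\cdots a_n$ with $1\neq a_i\in G_{v_i}$ is \emph{reduced} if whenever $v_i=v_j$ with $i<j$, there is $i<k<j$ with $v_k\notin\st(v_i)$. This depends only on the sequence $(v_i)$. By \cite{Gre90}, every element of $G$ has a reduced expression, which is unique up to exchanging consecutive factors whose types are adjacent. We will use the following consequences.
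\begin{enumerate}
\item Each $G_S$ is a retract of $G$, and $G_S\cap G_T=G_{S\cap T}$. If $S$ is a clique, then $G_S=\prod_{v\in S}G_v$.
\item The centralizer of a non-trivial element of $G_v$ is contained in $G_{\st(v)}$.
\item The buildings of any two graph products $G$ and $G'$ over $\Ga$ are isomorphic by a map which preserves types. Indeed, choose bijections $G_v\to G'_v$ preserving the identity, and apply them to each factor of a reduced expression.
\end{enumerate}

We view $G$ as a subgroup of $\Aut(\B)$ through left translations. The \emph{rank} of a flat $gG_S$ is $|S|$. If $W$ is a wall of type $v$, then each panel $P\in W$ meets each level of $W$ in exactly one chamber. This identifies $P$ with $Z_W$. The formula $(xG_{\lk(v)})\cdot a=xaG_{\lk(v)}$ defines a simply transitive right action of $G_v$ on $Z_W$, which we call the \emph{standard action}. Left translations preserve types and intertwine the standard actions.

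\begin{lem}
\label{lem:aut}
The group $\Aut(\B)$ is closed in $\Sym(\B)$. Each $f\in\Aut(\B)$ preserves rank, permutes the walls, and induces a bijection $Z_W\to Z_{fW}$ for every wall $W$.
\end{lem}

\begin{proof}
Suppose $f_n\to f$ with $f_n\in\Aut(\B)$. Let $F$ be a flat and $c\in F$. Only finitely many flats contain $f(c)$, so $f_n(F)$ is a fixed flat $F'$ along a subsequence. Since also $f_n^{-1}\to f^{-1}$, we get $f(F)=F'$. The same applies to $f^{-1}$, so $f\in\Aut(\B)$.

The rank of a flat is the length of a longest descending chain of flats starting from it. Two panels lie in the same wall exactly when they are joined by a sequence of panels in which consecutive terms are disjoint and lie in a common flat of rank $2$. Let $N$ be the union of the panels of $W$. Two chambers of $N$ lie in the same level exactly when they are joined by a chain of intersecting panels which are contained in $N$ and do not belong to $W$. All these descriptions are preserved by $f$.
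\end{proof}

\begin{remark}
The flats are the vertices of a $CAT(0)$ cube complex \cite{Dav98}, in which two nested flats are adjacent if their ranks differ by $1$. This is the building used in \cite{HH23,EH24}. The chambers are its vertices of finite valence, and the chambers of a flat are the chambers closest to it. So $\Aut(\B)$ is the group of cubical automorphisms of this complex.
\end{remark}

\begin{lem}
\label{lem:flat}
Suppose $H\to\Aut(\B)$ is cofinite on chambers. Then $H_F$ acts cofinitely on $F$ for each flat $F$. In particular, panel stabilizers are infinite.
\end{lem}

\begin{proof}
Fix a chamber $c$. The rule $hc\mapsto h^{-1}F$ induces a bijection from the $H_F$-orbits in $F\cap Hc$ to the $H_c$-orbits of flats in $HF$ which contain $c$. Corresponding stabilizers are conjugate in $H$. Hence $\vol(H_F\bs(F\cap Hc))=n_c/|H_c|$, where $n_c\le 2^{|V|}$ is the number of flats in $HF$ containing $c$. Now sum over the orbits $Hc$. The last statement holds because panels are infinite.
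\end{proof}

The next lemma is proved in \cite[Proposition 5.1]{HH23} and \cite[Section 16.2]{EH24}. We include a short argument which is enough in our setting.

\begin{lem}
\label{lem:icc}
Suppose $\Ga$ is Out-finite. Let $\nu$ be a finite measure on $\Aut(\B)$ which is invariant under conjugation by $G$. Then $\nu$ is concentrated on the identity.
\end{lem}

\begin{proof}
Let $W$ be the wall containing the panel $G_v$, and let $W'$ be a wall such that $\nu\{f\mid fW=W'\}>0$. Say $W'$ contains $kG_w$. By invariance, $W'$ has finite orbit under $G_W=G_{\st(v)}$. So a finite index subgroup of $G_{\st(v)}$ lies in $kG_{\st(w)}k^{-1}$. Since vertex groups are infinite, retracting onto $G_{V\setminus\st(w)}$ gives $\st(v)\subset\st(w)$. Thus $v=w$. Take $1\neq a\in G_v$ with $k^{-1}ak\in G_{\st(v)}$, and let $r$ be the retraction onto $G_{\st(v)}$. Then $k^{-1}ak=r(k)^{-1}ar(k)$, so $kr(k)^{-1}$ centralizes $a$. Hence $k\in G_{\st(v)}$ and $W'=W$.

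By conjugation, $\nu$-almost every $f$ fixes every wall, and so preserves every coset $cG_{\st(v)}$. No vertex of $\Ga$ lies in all stars, so $\bigcap_vcG_{\st(v)}=\{c\}$ and $f$ is the identity.
\end{proof}

\subsection{Couplings and their indices}
In a coupling $(\Omega,m)$ of $H$ and $G$, we let $H$ act on the left and $G$ on the right. For a measurable set $E$ invariant under both groups, we write $m(H\bs E)$ and $m(E/G)$ for the measures of fundamental domains in $E$.

\begin{definition}
\label{def:index}
The coupling has \emph{index $t$} if $m(H\bs E)=t\cdot m(E/G)$ for every such $E$. We write $H\sim_tG$ if there is a coupling of index $t$.
\end{definition}

In this case every invariant measurable function $\varphi\ge0$ satisfies
\begin{equation}
\label{eq:index}
\int_{H\bs\Omega}\varphi\,dm=t\int_{\Omega/G}\varphi\,dm.
\end{equation}
Every ergodic coupling has an index. Two groups are \emph{orbit equivalent} if and only if they have a coupling with a common fundamental domain \cite{Gab05}. Such a coupling has index $1$.

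\begin{lem}\
\label{lem:calculus}
\begin{enumerate}
\item If $H\sim_tG$, then $G\sim_{1/t}H$. If $H\sim_sJ$ and $J\sim_tG$, then $H\sim_{st}G$.
\item If $H\sim_tG$, then there is a coupling of index $t$ on which $H\times G$ acts freely.
\item Let $H$ be infinite and $t>0$. Then $H\sim_t\Z$ if and only if $H$ is amenable.
\end{enumerate}
\end{lem}

\begin{proof}
The first part of (1) is clear. For the second, take couplings $\Omega$ and $\Omega'$ with fundamental domains $X_H,X_J\subset\Omega$ and $X'_J,X'_G\subset\Omega'$. The quotient of $\Omega\times\Omega'$ by the diagonal action of $J$ is a coupling of $H$ and $G$, with fundamental domains $X_H\times X'_J$ and $X_J\times X'_G$. Let $E\subset\Omega\times\Omega'$ be the preimage of an invariant set, and let $\lambda$ be the restriction of the product measure to $E$. The function $\omega'\mapsto m\{\omega\in X_H\mid(\omega,\omega')\in E\}$ is invariant under $J$ and $G$. So (\ref{eq:index}) gives the first equality in
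$$\lambda(X_H\times X'_J)=t\,\lambda(X_H\times X'_G)=st\,\lambda(X_J\times X'_G).$$
The second is obtained in the same way from the other factor.

For (2), let $Y$ be a probability space with a free measure preserving action of $H$ and the trivial action of $G$. Then $H\times G$ acts freely on $Y\times\Omega$. To compute the index, apply (\ref{eq:index}) to the function which records the measure of the $Y$-slices of an invariant set.

Now we prove (3). Amenability is a measure equivalence invariant \cite[Section 3.1]{Fur11}. If $H$ is amenable, then $H\sim_1\Z$ by \cite{OW80}. Finally $\Z\sim_t\Z$, using the translations of $\R$ by $t$ and by $1$: an invariant set of density $\delta$ meets $[0,t)$ and $[0,1)$ in sets of measure $t\delta$ and $\delta$.
\end{proof}

The following is a form of the classical exhaustion argument.

\begin{lem}
\label{lem:domains}
Let $(\Sigma,m)$ be a coupling of $D$ and $A$ of index $t$, on which $D\times A$ acts freely. Let $\{D_i\}_{i\in I}$ be a countable family of finite subgroups of $D$ with $\sum_i1/|D_i|=t$. Then $D$ has a fundamental domain $\bigsqcup_iX_i$ such that each $X_i$ is a fundamental domain for $D_i\times A$.
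\end{lem}

\begin{proof}
Choose a fundamental domain $F$ for $D$ and a fundamental domain $F_i$ for each $D_i\times A$. The latter exists because $D_i$ is finite and acts freely on $\Sigma/A$. Each invariant set $E$ satisfies
\begin{equation}
\label{eq:balance}
m(E\cap F)=t\cdot m(E/A)=\sum_im(E\cap F_i).
\end{equation}
We match the abstract disjoint union of the $F_i$ with $F$. Run through the triples $(i,d,a)\in I\times D\times A$ in some order. At the stage $(i,d,a)$, let $F_{i,d,a}$ be the set of unmatched $\omega\in F_i$ such that $d\omega a$ is an unmatched point of $F$, and match each such $\omega$ with $d\omega a$.

Let $F^0$ and $F_i^0$ be the sets of points which are never matched. They still satisfy (\ref{eq:balance}), and no orbit of $D\times A$ meets both $F^0$ and some $F^0_i$. Taking $E$ to be the saturation of $F^0$ shows that $F^0$ is null. Taking $E=\Sigma$ then shows that each $F^0_i$ is null.

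Put $X_i=\bigcup_{d,a}F_{i,d,a}\,a$. This set is obtained from $F_i$ by moving pieces with elements of $A$, so it is a fundamental domain for $D_i\times A$. On the other hand, the sets $F_{i,d,a}\,a$ are obtained from a partition of $F$ by moving pieces with elements of $D$. So they are pairwise disjoint, and their union is a fundamental domain for $D$.
\end{proof}

Taking a single trivial subgroup, we see that $D\sim_1A$ if and only if $D$ and $A$ are orbit equivalent.

\subsection{Rigidity of couplings and quasi-isometries}
Let $\Omega$ be a coupling of $H$ and a graph product $G$, and let $\rho:H\to\Aut(\B)$ be a homomorphism. A measurable map $\theta:\Omega\to\Aut(\B)$ is \emph{$\rho$-equivariant} if
$$\theta(h\omega g)=\rho(h)\,\theta(\omega)\,g$$
for all $h\in H$, $g\in G$ and almost all $\omega$. The following is \cite[Proposition 16.5]{EH24}; the case of RAAGs is in \cite[Section 6]{HH23}.

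\begin{thm}
\label{thm:EH}
Let $G$ be a graph product of countably infinite groups over an Out-finite graph, and let $\Omega$ be a coupling of a countable group $H$ and $G$. Then there are a homomorphism $\rho:H\to\Aut(\B)$ and a $\rho$-equivariant map $\Omega\to\Aut(\B)$.
\end{thm}

In Section~\ref{sec:qi} we will also need the analogous result for quasi-isometries. We give $G(\Ga)$ its standard word metric.

\begin{thm}[\cite{Hua17,HK18}]
\label{thm:HK}
Suppose $\Ga$ is Out-finite and $H$ is a finitely generated group quasi-isometric to $G(\Ga)$. Then there are an action $H\to\Aut(\B)$ and a constant $K$ such that chamber stabilizers are finite, there are finitely many orbits of chambers, and each element of $H$ acts as a $K$-bi-Lipschitz map.
\end{thm}

The references state that the quasi-action of $H$ is equivalent to an action by flat-preserving bijections which are uniform quasi-isometries; see also \cite[Section 4]{Hua18}. This gives the statement above, since the quasi-action is proper and cobounded, and a bijective quasi-isometry of $G(\Ga)$ is bi-Lipschitz with controlled constant.

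\section{The action associated with a coupling}
\label{sec:necessary}

In this section $\Ga$ is arbitrary. We fix a coupling $(\Omega,m)$ of $H$ and $G$, an action $\rho$ and a $\rho$-equivariant map $\theta$. Our goal is Proposition~\ref{prop:necessary}.

For a chamber $c$, a flat $F$ and a clique $S$, we define
$$\Omega_c=\{\omega\mid\theta(\omega)(1)=c\}\quad\text{and}\quad\Omega_{F,S}=\{\omega\mid\theta(\omega)(G_S)=F\}.$$
Since $\theta(\omega g)(1)=\theta(\omega)(g)$, each $\Omega_c$ is a fundamental domain for $G$. Moreover $h\Omega_c=\Omega_{hc}$, and
\begin{equation}
\label{eq:pieces}
\bigsqcup_S\Omega_{F,S}=\bigsqcup_{c\in F}\Omega_c.
\end{equation}

\begin{lem}\
\label{lem:restrict}
\begin{enumerate}
\item The action $\rho$ is cofinite on chambers, and $\Omega$ has index $\vol(H\bs\B)$.
\item If $\Omega_{F,S}$ is not null, then it is a coupling of $H_F$ and $G_S$ of index $\vol(H_F\bs F)$.
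\end{enumerate}
\end{lem}

\begin{proof}
The group $H_c$ acts freely on $\Omega_c$ with a fundamental domain, and $0<m(\Omega_c)<\infty$. So $H_c$ is finite. Let $E\subset\Omega$ be invariant. The sets $E\cap\Omega_c$ partition $E$, each has measure $m(E/G)$, and $H$ permutes them as it permutes the chambers. Hence
$$m(H\bs E)=\sum_{c\in H\bs\B}\frac{m(E/G)}{|H_c|}.$$
The left side is finite, and (1) follows.

The set $\Omega_{F,S}$ is invariant under $H_F$ and $G_S$. Let $E\subset\Omega_{F,S}$ be invariant under these groups. The sets $E\cap\Omega_c$ with $c\in F$ partition $E$, and each of them is a fundamental domain for $G_S$ in $E$. The same computation gives $m(H_F\bs E)=\vol(H_F\bs F)\,m(E/G_S)$. This is finite by Lemma~\ref{lem:flat}.
\end{proof}

\begin{lem}
\label{lem:orbits}
The action $\rho$ satisfies \textup{(A3)}.
\end{lem}

\begin{proof}
The space $X=\Omega/G$ carries a finite $H$-invariant measure. Fix a wall $W$ and a level $z\in Z_W$. For $\omega\in\Omega$, let $u$ be the type of the wall $\theta(\omega)^{-1}W$. For $z'\in Z_W$, let $\delta_\omega(z')\in G_u\subset G$ be the element which sends $\theta(\omega)^{-1}z$ to $\theta(\omega)^{-1}z'$ under the standard action. Left translations intertwine the standard actions, so $\delta_\omega$ depends only on the class $x\in X$ of $\omega$. The map $\delta_x:Z_W\to G$ is injective. If $h\in H_W$ fixes $z$, then
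$$\delta_{hx}(hz')=\delta_x(z').$$

Given $z'$, choose $a\in G$ such that $\delta_x(z')=a$ on a set of positive measure. For $z''\in Z_W$, put $X(z'')=\{x\mid\delta_x(z'')=a\}$. These sets are pairwise disjoint, and $X(hz')=hX(z')$ for $h$ as above. Since $X$ has finite measure, there are only finitely many levels of the form $hz'$.
\end{proof}

\begin{prop}
\label{prop:necessary}
Some conjugate of $\rho$ is admissible.
\end{prop}

\begin{proof}
There are countably many sets $\Omega_{P,\{v\}}$ with $P$ a panel and $v\in V$. So we can choose $\omega_0$ whose $G$-orbit avoids all those which are null. Put $f=\theta(\omega_0)$, and replace $\rho$ by $f^{-1}\rho f$ and $\theta$ by $f^{-1}\theta$. This only reindexes the sets $\Omega_{P,\{v\}}$, and now $\theta(\omega_0)$ is the identity. For a panel $P=gG_v$ we have $\omega_0g\in\Omega_{P,\{v\}}$, so this set is not null. Then (A1) and (A2) follow from Lemma~\ref{lem:restrict}, and (A3) from Lemma~\ref{lem:orbits}.
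\end{proof}

\section{Invariant random atlases}
\label{sec:atlas}

\subsection{Motivating discussion and overview}
We now want to produce a coupling from an admissible action. Suppose first that $G=G(\Ga)$ and that $H$ preserves types. If the levels of each wall could be arranged in a bi-infinite sequence, in an $H$-invariant way, then $H$ would be conjugate to a group of left translations. This already fails for a graph product of copies of $\Z^2$, where $H_W$ acts on $Z_W=\Z^2$ by translations. However, the Ornstein--Weiss theorem gives a \emph{random} arrangement of $\Z^2$ whose law is translation invariant, and this is all that a coupling requires.

In general $H_W$ induces more permutations of $Z_W$ than the stabilizer of one panel does. For example, it could act on $\Z^2$ through $\Z^2\rtimes M$ with $M\le GL(2,\Z)$. If $M$ is finite, we can average the law over $M$. If $M$ is infinite, there is no invariant law, by the argument of Lemma~\ref{lem:orbits}. Condition (A3) allows level stabilizers with infinite image in $\Sym(Z_W)$, but it forces the closure of this image to be compact. So averaging is still possible.

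Finally, $H$ may not preserve types. We deal with this by allowing the stabilizer of an atlas to be larger than $G$. It will be a locally compact group containing $G$ as a lattice.

\subsection{An atlas for a graph product}
\label{subsec:atlas}
We say $G$ is \emph{normalized} if $G_v\sim_1G_w$ implies $G_v\cong G_w$. Every RAAG is normalized. In this subsection and the next one, $G$ is normalized and $\Ga$ is arbitrary.

For each isomorphism class of vertex groups we fix a \emph{model group}, and we identify every $G_v$ in this class with it. Let $A_W$ be the model group for the type of a wall $W$. Let $\cU\le\Aut(\B)$ be the closed subgroup of those $f$ such that $A_{fW}=A_W$ for every $W$.

Every admissible action takes values in $\cU$. Indeed, let $P$ be a panel of type $v$, and suppose $hP$ has type $w$. The actions of $H_P$ on $P$ and of $H_{hP}$ on $hP$ are isomorphic. So (A2) and Lemma~\ref{lem:calculus} (1) give $G_v\sim_1G_w$.

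\begin{definition}
\label{def:atlas}
A \emph{chart} on a wall $W$ is a simply transitive right action of $A_W$ on $Z_W$. The charts form a Borel subset $\Ch(W)$ of the product space $Z_W^{Z_W\times A_W}$. An \emph{atlas} is an element of $\A=\prod_W\Ch(W)$. The \emph{reference atlas} $\fa_0$ consists of the standard actions.
\end{definition}

The group $\Sym(Z_W)$ acts continuously on $\Ch(W)$, and $\cU$ acts on $\A$ by transporting charts along the bijections $Z_W\to Z_{fW}$. The next lemma is a version for graph products of a construction in \cite[Section 5]{Hua17} and \cite[Section 5]{Hua16}.

\begin{lem}
\label{lem:develop}
There is a Borel map $s:\A\to\cU$ such that $s(\fa)$ preserves types and $s(\fa)\fa_0=\fa$ for every $\fa\in\A$.
\end{lem}

\begin{proof}
Fix $\fa$. The panels of type $v$ partition $\B$, and each of them is identified with the set of levels of its wall. So $\fa$ defines a right action $\ast$ of $G_v$ on $\B$, which is simply transitive on each panel of type $v$.

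Let $v$ and $w$ be adjacent, and consider a flat $cG_vG_w\cong G_v\times G_w$. Its panels of type $v$ belong to a single wall, and the level of $cab$ in this wall depends only on $a\in G_v$. Thus $G_v$ acts on the flat by permutations of the first coordinate which do not depend on the second. The symmetric statement holds for $G_w$, so the two actions commute. Hence $\ast$ extends to a right action of $G$. The orbits of $G_S$ under $\ast$ are the left cosets of $G_S$, for every $S\subset V$. In particular, $\ast$ is transitive.

If $g=a_1\cdots a_n$ is reduced and $n\ge1$, then $c\ast g=cb_1\cdots b_n$, where $b_i$ is a non-trivial element of the vertex group containing $a_i$. The product $b_1\cdots b_n$ is reduced, so $c\ast g\neq c$. Therefore $s(\fa)(g)=1\ast g$ defines a bijection of $\B$, and it sends $gG_S$ onto $s(\fa)(g)G_S$. Since $s(\fa)(ga)=s(\fa)(g)\ast a$, it carries $\fa_0$ to $\fa$. For each $g$, the chamber $1\ast g$ is found by evaluating finitely many charts in succession, so $s$ is Borel.
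\end{proof}

\begin{lem}
\label{lem:L}
Let $L$ be the stabilizer of $\fa_0$ in $\cU$. Then $L$ is locally compact and unimodular, it contains $G$, and its chamber stabilizers are compact and open.
\end{lem}

\begin{proof}
The group $L$ is closed and contains $G$. Let $l\in L$, $c\in\B$ and $a\in G_v$. Then $l(ca)=l(c)a'$, where $a'$ is the copy of $a$ in some vertex group with the same model as $G_v$. So an element of $L_c$ can send $ca_1\cdots a_n$ to at most $|V|^n$ chambers. Now apply Lemma~\ref{lem:lattice} with $D=G$.
\end{proof}

\begin{lem}
\label{lem:coupling}
Let $\rho:H\to\cU$ be cofinite on chambers, and suppose it preserves a probability measure $\mu$ on $\A$. Then there is a coupling $\Omega$ of $H$ and $G$ with a $\rho$-equivariant map $\theta$. If $\mu$ is concentrated on $\A'\subset\A$, then $\theta(\omega)\in s(\A')L$ for almost every $\omega$.
\end{lem}

\begin{proof}
Normalize the Haar measure of $L$ so that the stabilizer of the chamber $1$ has measure $1$. The map $(\fa,l)\mapsto s(\fa)l$ is a Borel bijection from $\A\times L$ to $\cU$. Let $\eta$ be the image of the product of $\mu$ and the Haar measure. Since $L$ is unimodular, $\eta$ is invariant under right multiplication by $G$. For $h\in H$ we have
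$$\rho(h)s(\fa)l=s(h\fa)\,\beta(h,\fa)\,l,\quad\text{where}\quad\beta(h,\fa)=s(h\fa)^{-1}\rho(h)s(\fa)\in L.$$
By Fubini's theorem, $\eta$ is also invariant under left multiplication by $\rho(H)$. The set $\cU(c)=\{f\in\cU\mid f(1)=c\}$ is a fundamental domain for $G$. It has measure $1$, because for each $\fa$, the condition $s(\fa)l(1)=c$ defines a coset of the stabilizer of $1$ in $L$.

Take a probability space $Y$ with a free measure preserving action of $H$. Put $\Omega=Y\times\cU$, with $H$ acting diagonally and $G$ acting on the second factor. Both actions are free, and $Y\times\cU(1)$ is a fundamental domain for $G$. Let $Y_c\subset Y$ be a fundamental domain for the finite group $H_c$. Then $\bigsqcup_{c\in H\bs\B}Y_c\times\cU(c)$ is a fundamental domain for $H$, of measure $\vol(H\bs\B)<\infty$. We take $\theta$ to be the projection to $\cU$.
\end{proof}

\subsection{Randomizing the charts}

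\begin{prop}
\label{prop:random}
Suppose $G$ is normalized. Then every admissible action preserves a probability measure on $\A$.
\end{prop}

\begin{proof}
We proceed in three steps. In the first two, we fix a wall $W$ and a panel $P\in W$. Put $D=H_P$ and $A=A_W$. Then $D\le H_W$, and the identification of $P$ with $Z_W$ is $D$-equivariant. By Lemma~\ref{lem:flat}, $D$ acts cofinitely on $Z_W$.

\smallskip
\textbf{Step 1: We find a $D$-invariant probability measure on $\Ch(W)$.}

Let $\{z_i\}_{i\in I}$ represent the $D$-orbits in $Z_W$, and let $D_i$ be the stabilizer of $z_i$ in $D$. By (A2) and Lemma~\ref{lem:calculus} (2), there is a coupling $\Sigma$ of $D$ and $A$ of index $\sum_i1/|D_i|$, on which $D\times A$ acts freely. Let $\bigsqcup_iX_i$ be the fundamental domain given by Lemma~\ref{lem:domains}. Define a $D$-equivariant map $\pi:\Sigma\to Z_W$ by
$$\pi(d\omega)=dz_i\qquad(d\in D,\ \omega\in X_i).$$
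The fibre over $z_i$ is $D_iX_i$, which is a fundamental domain for $A$. By equivariance, so is every fibre. In other words, $\pi$ maps almost every $A$-orbit bijectively onto $Z_W$.

Transporting the action of $A$ along these bijections gives a measurable $D$-equivariant map $\Sigma/A\to\Ch(W)$. Let $\nu_0$ be the image of the normalized $D$-invariant measure on $\Sigma/A$.

\smallskip
\textbf{Step 2: We find an $H_W$-invariant probability measure on $\Ch(W)$.}

Let $L_W$ be the closure of the image of $H_W$ in $\Sym(Z_W)$, and let $\bar D$ be the image of $D$. The stabilizer of a level in $L_W$ has the same orbits as its stabilizer in $H_W$, and these are finite by (A3). The kernel of $D\to\bar D$ is finite, so $\bar D$ acts cofinitely. By Lemma~\ref{lem:lattice}, $\bar D$ is a lattice in $L_W$. Since $\nu_0$ is $\bar D$-invariant, we can define
$$\nu_W=\int_{L_W/\bar D}l_\ast\nu_0\;d(l\bar D),$$
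using the invariant probability measure on $L_W/\bar D$. Then $\nu_W$ is invariant under $L_W$, hence under $H_W$.

\smallskip
\textbf{Step 3: We assemble the walls.}

Carry out the first two steps for one wall $W$ in each $H$-orbit, and put $\nu_{hW}=h_\ast\nu_W$. This is well-defined by Step 2. Then $h_\ast\nu_{W'}=\nu_{hW'}$ for every wall $W'$ and every $h\in H$. So the product of all the $\nu_{W'}$ is an $H$-invariant probability measure on $\A$.
\end{proof}

\begin{remark}
\label{rmk:support}
The following refinement will be used in Section~\ref{sec:qi}. Let $T_W\subset\Ch(W)$ be closed sets with $hT_W=T_{hW}$ for all $h$ and $W$. Then $T_W$ is $L_W$-invariant. So if we begin Step 2 with any $D$-invariant probability measure on $T_W$, the final measure is concentrated on $\prod_WT_W$.
\end{remark}

\subsection{Recognizing the measure equivalence class}

\begin{thm}
\label{thm:sufficient}
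Let $G$ be a graph product of countably infinite groups over any finite graph. If $H$ has an admissible action on $\B$, then $H\sim_tG$ with $t=\vol(H\bs\B)$.
\end{thm}

\begin{proof}
If $G$ is normalized, this follows from Proposition~\ref{prop:random}, Lemma~\ref{lem:coupling} and Lemma~\ref{lem:restrict} (1).

In general, $\sim_1$ is an equivalence relation on the vertex groups. Choose one group in each class, and use it in place of all groups of that class. This gives a normalized graph product $G'$ over $\Ga$. Identify its building with $\B$ by an isomorphism which preserves types. By Lemma~\ref{lem:calculus} (1), an action is admissible with respect to $G$ if and only if it is admissible with respect to $G'$. Thus $H\sim_tG'$.

The action of $G$ by left translations is also admissible: it is simply transitive on chambers, the stabilizer of a panel $gG_v$ is $gG_vg^{-1}$, and the stabilizer of a level of $W$ acts trivially on $Z_W$. Thus $G\sim_1G'$, and so $H\sim_tG$.
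\end{proof}

\begin{thm}
\label{thm:main}
Let $G$ be a graph product of countably infinite groups over an Out-finite graph, and let $H$ be a countable group.
\begin{enumerate}
\item $H$ is measure equivalent to $G$ if and only if $H$ has an admissible action on $\B$.
\item Any two admissible actions of $H$ are conjugate in $\Aut(\B)$.
\item Given an admissible action, every coupling of $H$ and $G$ has index $\vol(H\bs\B)$, and the two groups are orbit equivalent if and only if $\vol(H\bs\B)=1$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (1) follows from Theorem~\ref{thm:EH}, Proposition~\ref{prop:necessary} and Theorem~\ref{thm:sufficient}.

For (2), we may replace $G$ by the group $G'$ from the previous proof and assume that $G$ is normalized. Let $\rho_1$ and $\rho_2$ be admissible. Proposition~\ref{prop:random} and Lemma~\ref{lem:coupling} give couplings $\Omega_i$ with $\rho_i$-equivariant maps $\theta_i$. Applying Theorem~\ref{thm:EH} to $\Omega_1\sqcup\Omega_2$, we get an action $\rho$ and a $\rho$-equivariant map $\theta$. We show that each $\rho_i$ is conjugate to $\rho$.

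The map $\psi(\omega)=\theta(\omega)\theta_i(\omega)^{-1}$ on $\Omega_i$ descends to $X=\Omega_i/G$, and satisfies
\begin{equation}
\label{eq:psi}
\psi(hx)=\rho(h)\psi(x)\rho_i(h)^{-1}.
\end{equation}
Define $\Psi:\Omega_i\times X\to\Aut(\B)$ by $\Psi(\omega,x)=\theta(\omega)^{-1}\psi(x)\theta_i(\omega)$. Then
$$\Psi(h\omega,hx)=\Psi(\omega,x)\quad\text{and}\quad\Psi(\omega g,x)=g^{-1}\Psi(\omega,x)g.$$
The quotient $H\bs(\Omega_i\times X)$ has a finite $G$-invariant measure, and its image under $\Psi$ is invariant under conjugation by $G$. By Lemma~\ref{lem:icc}, $\Psi$ is the identity almost everywhere. This means that $\psi(x)=\psi(\omega)$ for almost every pair, so $\psi$ is essentially constant. By (\ref{eq:psi}), its value conjugates $\rho_i$ to $\rho$.

Now we prove (3). By Theorem~\ref{thm:EH}, Lemma~\ref{lem:restrict} (1) and Proposition~\ref{prop:necessary}, every coupling has an index, which is the covolume of some admissible action. By (2), this number does not depend on the action. The statement on orbit equivalence follows from the comment after Lemma~\ref{lem:domains}.
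\end{proof}

\begin{cor}
\label{cor:raag}
Suppose $\Ga$ is Out-finite. A countable group is measure equivalent to $G(\Ga)$ if and only if it has an action on $\B$ satisfying the three conditions of Theorem~\ref{intro:raag}. This action is unique up to conjugacy.
\end{cor}

\begin{proof}
Conditions (1) and (3) restate (A1) and (A3). Given (A1), condition (2) is equivalent to (A2) by Lemma~\ref{lem:flat} and Lemma~\ref{lem:calculus} (3).
\end{proof}

\section{Measure equivalence and quasi-isometry}
\label{sec:qi}

Throughout this section $\Ga$ is Out-finite and $G=G(\Ga)$. Then $\cU=\Aut(\B)$, and $L$ acts by isometries of the word metric $d$.

A chart $\alpha\in\Ch(W)$ defines a metric on $Z_W$ by $d_\alpha(z,z\cdot n)=|n|$. We denote the metric given by the standard action by $d_W$. Under the identification of a panel $P\in W$ with $Z_W$, the metric $d$ corresponds to $d_W$. Every edge of the Cayley graph lies in a panel. So an element of $\Aut(\B)$ is $K$-bi-Lipschitz if and only if all the bijections it induces between sets of levels are $K$-bi-Lipschitz for the metrics $d_W$.

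Following \cite{Sha04}, $H$ and $G$ are \emph{uniformly measure equivalent} if they have a coupling with fundamental domains $X_H$ and $X_G$, such that each $hX_G$ is covered by finitely many $G$-translates of $X_G$, and each $X_Hg$ is covered by finitely many $H$-translates of $X_H$.

\begin{thm}
\label{thm:qi}
Every finitely generated group $H$ quasi-isometric to $G$ is uniformly measure equivalent to $G$.
\end{thm}

\begin{proof}
Take the action and the constant $K$ from Theorem~\ref{thm:HK}. Condition (A1) is clear, and (A3) holds because $H_W$ acts on $(Z_W,d_W)\cong\Z$ by $K$-bi-Lipschitz maps. The stabilizer of a panel $P$ acts on $P\cong\Z$ by $K$-bi-Lipschitz maps with finite stabilizers. So its finitely generated subgroups grow at most linearly, and it is amenable. Thus the action is admissible.

Consider the charts $\alpha\in\Ch(W)$ with $K^{-1}d_W\le d_\alpha\le Kd_W$. They form a compact set: each $z\cdot n$ has finitely many possible values, and transitivity passes to limits since $z\cdot n=z'$ forces $|n|\le Kd_W(z,z')$. This set contains the chart of $h\fa_0$ on $W$ for every $h\in H$. Let $T_W$ be the closure of the set of these charts. Then $T_W$ is compact and non-empty, and $hT_W=T_{hW}$.

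For $P\in W$, the amenable group $H_P$ preserves a probability measure on $T_W$. By Remark~\ref{rmk:support}, $H$ preserves a probability measure on $\A'=\prod_WT_W$. For $\fa\in\A'$, the map $s(\fa)$ is $K$-bi-Lipschitz. So Lemma~\ref{lem:coupling} gives a coupling in which $\theta(\omega)$ is $K$-bi-Lipschitz for almost every $\omega$.

Let $R\subset\B$ be a finite set of orbit representatives. Take $X_G=\Omega_1$ and $X_H\subset\bigcup_{c\in R}\Omega_c$, with $\Omega_c$ as in Section~\ref{sec:necessary}. If $\omega\in hX_G$, then $\omega g\in X_G$ for $g=\theta(\omega)^{-1}(1)$, and $d(1,g)\le Kd(1,h1)$. This leaves finitely many possibilities for $g$. Conversely, $X_Hg$ lies in the union of the sets $\Omega_c$ with $d(c,R)\le Kd(1,g)$. There are finitely many such $c$, and each $\Omega_c$ is covered by the finitely many sets $hX_H$ with $c\in hR$.
\end{proof}

The next lemma is essentially Step 3 in the proof of \cite[Theorem 1]{HH23}. We deduce it from (A3).

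\begin{lem}
\label{lem:cyclic}
Suppose $H$ has an admissible action with finitely many orbits of chambers and virtually cyclic panel stabilizers. Then $H$ is finitely generated and quasi-isometric to $G$.
\end{lem}

\begin{proof}
Take a wall $W$, a panel $P\in W$ and an infinite cyclic subgroup $C\le H_P$ of finite index. Then $C$ acts freely on $Z_W$ with finitely many orbits, say $k$. Choose a chart $\alpha$ in which a generator of $C$ acts as $z\mapsto z\cdot k$.

We claim that $d_\alpha(hz,h(z\cdot1))$ is bounded for $h\in H_W$ and $z\in Z_W$. After composing $h$ on both sides with elements of $C$, we may assume that $z$ and $hz$ lie in a fixed finite set. Once $z$ and $hz$ are given, $h$ ranges over a coset of the stabilizer of $z$. So (A3) leaves finitely many possibilities for $h(z\cdot1)$, and the claim follows. Thus $H_W$ acts on $(Z_W,d_\alpha)$ by uniformly bi-Lipschitz maps.

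There are finitely many orbits of walls. Choose such a chart on one wall in each orbit, and transport it to every other wall of the orbit by some element of $H$. We obtain an atlas $\fa$ in which all maps $Z_W\to Z_{hW}$ induced by $H$ are uniformly bi-Lipschitz. After conjugating by $s(\fa)^{-1}$, the group $H$ acts on $(G,d)$ by uniformly bi-Lipschitz maps, with finite stabilizers and finitely many orbits. The \v{S}varc--Milnor lemma finishes the proof.
\end{proof}

\begin{cor}
\label{cor:dim}
Suppose each vertex of $\Ga$ lies in a clique with $n$ vertices. Let $H$ act geometrically on a $CAT(0)$ cube complex of dimension $\le n$. Then $H$ is measure equivalent to $G$ if and only if it is quasi-isometric to $G$. If $\Ga$ is star-rigid and has no induced $4$-cycle, this happens if and only if $H$ is commensurable with $G$ up to a finite kernel.
\end{cor}

\begin{proof}
One direction is Theorem~\ref{thm:qi}. For the other, take a coupling, and the admissible action given by Theorem~\ref{thm:EH} and Proposition~\ref{prop:necessary}. The finite subgroups of $H$ have bounded order, so (A1) implies that there are finitely many orbits of chambers. By Lemma~\ref{lem:cyclic}, it remains to show that the stabilizer of a panel $P_1$ is virtually cyclic.

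Choose a flat $F\supset P_1$ of rank $n$ and a chamber $c\in P_1$. Write $F=P_1\times\cdots\times P_n$, where the $P_i$ are the panels of $F$ through $c$. By (\ref{eq:pieces}) and Lemma~\ref{lem:restrict} (2), $H_F$ is measure equivalent to $\Z^n$, hence amenable. By the Tits alternative \cite{SW05} and the flat torus theorem \cite[Chapter II.7]{BH99}, it has a finite index subgroup $M\cong\Z^k$ with $k\le n$. We may assume that $M$ preserves the wall of each $P_i$, so it acts on $F$ coordinatewise.

Let $M_i=M\cap H_{P_i}$. Since $P_i$ lies in finitely many flats, $M_i$ has finite index in the infinite group $H_{P_i}$. Each $M_j$ fixes the $i$-th coordinate of $c$ for all $i\neq j$. So if $m_1\cdots m_n=1$ with $m_i\in M_i$, then each $m_i$ fixes $c$. Then $m_i$ has finite order, and is trivial. Thus the sum of the $M_i$ is direct, and each of them has rank exactly $1$.

The last statement follows from \cite[Theorem 1.2]{Hua18}. It says that for such $\Ga$, a group quasi-isometric to $G$ is commensurable with $G$ up to a finite kernel.
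\end{proof}

We finish with a family of groups which shows the role of (A3). Fix $v\in V$ and an infinite amenable group $A$. Let $G'$ be the graph product over $\Ga$ with vertex group $A$ at $v$ and $\Z$ elsewhere, and identify its building with $\B$. An automorphism of $A$ extends to $G'$ by the identity on the other vertex groups. So $G'\rtimes\Aut(A)$ acts on $\B$ by $(g,\sigma)x=g\sigma(x)$.

Let $\chi:G'\to\Aut(A)$ be a homomorphism which is trivial on $A$. Then $\chi\circ\sigma=\chi$ for all $\sigma\in\Aut(A)$, so
$$H_\chi=\{(g,\chi(g))\mid g\in G'\}$$
is a subgroup. It acts simply transitively on chambers. The stabilizer of a flat is free abelian or of the form $A\rtimes\Z^k$, hence amenable. On a wall of type other than $v$, the stabilizer of a level fixes all levels. On the wall containing the panel $A$, the set of levels is $A$, and the stabilizer of the level $1$ acts through $\chi(G'_{\lk(v)})$. So the action is admissible exactly when $\chi(G'_{\lk(v)})$ has finite orbits on $A$.

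\begin{example}
\label{ex:good}
Let $p$ be a prime and $A=\Z[1/p]/\Z$. Let $\chi$ send one vertex of $\lk(v)$ to multiplication by $1+p$, and all other vertices to the identity. This automorphism has infinite order and finite orbits. By Theorem~\ref{thm:main}, $H_\chi$ is orbit equivalent to $G(\Ga)$.

However, $H_\chi$ is not commensurable with any graph product of infinite amenable groups over $\Ga$. Indeed, the conditions of Theorem~\ref{intro:raag} pass to finite index subgroups. A common finite index subgroup would have two admissible actions. In one of them, some level stabilizer has infinite image in $\Sym(Z_W)$, and in the other all these images are trivial. This contradicts uniqueness.
\end{example}

\begin{example}
\label{ex:bad}
Since $\Ga$ is Out-finite, $\lk(v)$ contains two non-adjacent vertices $a$ and $b$. Let $A=\Z^2$, and define $\chi$ by
$$\chi(a)=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad\chi(b)=\begin{pmatrix}1&0\\2&1\end{pmatrix},$$
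with all other vertices sent to the identity. Then $H_\chi$ acts simply transitively on chambers, and its flat stabilizers are polycyclic. It contains $\Z^2\rtimes\langle\chi(a),\chi(b)\rangle$, which has finite index in $\Z^2\rtimes SL(2,\Z)$. This subgroup has property (T) relative to $\Z^2$, so $H_\chi$ does not have the Haagerup property. RAAGs have this property, since they act properly on $CAT(0)$ cube complexes (see \cite{CCJJV01} for both facts). As the Haagerup property is a measure equivalence invariant \cite[Section 3.1]{Fur11}, $H_\chi$ is not measure equivalent to any RAAG.
\end{example}

\begin{thebibliography}{CCJJV01}

\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[CCJJV01]{CCJJV01} P.-A.~Cherix, M.~Cowling, P.~Jolissaint, P.~Julg and A.~Valette, \emph{Groups with the Haagerup property}, Progr. Math. 197, Birkh\"auser, 2001.

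\bibitem[Dav98]{Dav98} M.~Davis, \emph{Buildings are $CAT(0)$}, in Geometry and cohomology in group theory, London Math. Soc. Lecture Note Ser. 252, Cambridge Univ. Press, 1998.

\bibitem[EH24]{EH24} A.~Escalier and C.~Horbez, \emph{Graph products and measure equivalence: classification, rigidity, and quantitative aspects}, arXiv:2401.04635.

\bibitem[Fur99]{Fur99} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).

\bibitem[Fur11]{Fur11} A.~Furman, \emph{A survey of measured group theory}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[Gab02]{Gab02} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).

\bibitem[Gab05]{Gab05} D.~Gaboriau, \emph{Examples of groups that are measure equivalent to the free group}, Ergodic Theory Dynam. Systems 25 (2005).

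\bibitem[Gre90]{Gre90} E.~Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem[Gro93]{Gro93} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[HH22]{HH22} C.~Horbez and J.~Huang, \emph{Measure equivalence classification of transvection-free right-angled Artin groups}, J. \'Ec. polytech. Math. 9 (2022); arXiv:2010.03613.

\bibitem[HH23]{HH23} C.~Horbez and J.~Huang, \emph{Integrable measure equivalence rigidity of right-angled Artin groups via quasi-isometry}, arXiv:2309.12147.

\bibitem[HH24]{HH24} C.~Horbez and J.~Huang, \emph{Measure equivalence classification of right-angled Artin groups: the finite $\mathrm{Out}$ classes}, arXiv:2412.08560.

\bibitem[Hua16]{Hua16} J.~Huang, \emph{Quasi-isometric classification of right-angled Artin groups II: several infinite out cases}, arXiv:1603.02372.

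\bibitem[Hua17]{Hua17} J.~Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017).

\bibitem[Hua18]{Hua18} J.~Huang, \emph{Commensurability of groups quasi-isometric to RAAGs}, Invent. Math. 213 (2018).

\bibitem[HK18]{HK18} J.~Huang and B.~Kleiner, \emph{Groups quasi-isometric to right-angled Artin groups}, Duke Math. J. 167 (2018).

\bibitem[Kid10]{Kid10} Y.~Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. 171 (2010).

\bibitem[Kid11]{Kid11} Y.~Kida, \emph{Rigidity of amalgamated free products in measure equivalence}, J. Topol. 4 (2011).

\bibitem[Lau95]{Lau95} M.~Laurence, \emph{A generating set for the automorphism group of a graph group}, J. London Math. Soc. 52 (1995).

\bibitem[OW80]{OW80} D.~Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980).

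\bibitem[SW05]{SW05} M.~Sageev and D.~Wise, \emph{The Tits alternative for $CAT(0)$ cubical complexes}, Bull. London Math. Soc. 37 (2005).

\bibitem[Ser89]{Ser89} H.~Servatius, \emph{Automorphisms of graph groups}, J. Algebra 126 (1989).

\bibitem[Sha04]{Sha04} Y.~Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004).

\end{thebibliography}

\end{document}
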